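\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[On polynomial generators of free group factors]{On polynomial generators of free group factors and planar algebra factors}
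\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that free entropy dimension takes the value $n$ on every generating tuple of $L(\F_n)$ which lies in the group algebra, or which consists of polynomials in $n$ free semicircular generators. We prove the corresponding statement for the factor of a finite-depth planar algebra, determine the closable derivations of its graded algebra, and obtain the dimension formula proposed by Curran, Jones and Shlyakhtenko.
\end{abstract}

\maketitle

\section*{Introduction}

Voiculescu \cite{voi3} attached to each self-adjoint tuple $X$ in a tracial von Neumann algebra a number $\delta_0(X)$, its \textit{free entropy dimension}, which equals $n$ for $n$ free semicircular elements. He proved that it depends only on the algebra generated by $X$ \cite{voi4}, and asked whether it depends only on the von Neumann algebra. A natural family of test cases comes from subfactors. Guionnet, Jones and Shlyakhtenko \cite{gjs1} associated to a subfactor planar algebra $\mc P$ of modulus $\delta>1$ a graded algebra $Gr_0(\mc P)$, whose completion is a II$_1$ factor $M_0$. If $\mc P$ has finite depth and global index $I$, then $M_0\simeq L(\F_{r_0})$ by \cite{gjs2} (see also \cite{ks}), with
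\begin{equation*}
r_0=1+2I(\delta-1).
\end{equation*}

To account for this number, Curran, Jones and Shlyakhtenko \cite{cjs} used the symmetric enveloping algebra to construct diagrammatic derivations $\delta_Q$ on $A=Gr_0(\mc P)$. These belong to the module $\Der_c(A)$ of closable derivations $A\to A\otimes A^{op}$. In \cite[Remark 4.8]{cjs} they proposed that for generators $X$ of $M_0$ one should have
\begin{equation*}
\delta_0(X)=\dim_{M_0\otimes M_0^{op}}\overline{\{\partial(X):\partial\in\Der_c(A)\}}=r_0, \tag{$*$}
\end{equation*}
and asked whether the $\delta_Q$ exhaust $\Der_c(A)$. It has since been shown that all the free group factors are isomorphic \cite{oai}, and that even the C$^*$-algebra of $n\geq2$ free semicircular elements is independent of $n$ \cite{shl5}. So Voiculescu's question has a negative answer, and $r_0$ is not an invariant of $M_0$.

We prove here that invariance does hold when the new generators are polynomials, with no assumption on how the old generators are recovered from them. Let $\mc A$ be the group algebra $\C\F_n$, or the algebra of polynomials in $n$ free semicircular elements. Our main result is a Jacobian criterion: \textit{if $Y\in\mc A$ lies in the von Neumann algebra generated by self-adjoint $X_1,\dotsc,X_m\in\mc A$, then every derivation from $\mc A$ into the coarse bimodule which vanishes on the $X_i$ also vanishes on $Y$.} It follows that $\delta_0(X)=n$ for every generating tuple $X$ in $\mc A$. In particular $L(\F_n)$ is not generated by fewer than $n$ self-adjoint elements of $\mc A$, and for $m\neq n$ no isomorphism $L(\F_m)\to L(\F_n)$ takes $\C\F_m$ into $\C\F_n$. The criterion also holds for graph algebras, and we use it to prove $(*)$ for every generating tuple in $Gr_0(\mc P)$. We show moreover that the $\delta_Q$ exhaust $\Der_c(A)$ if and only if $\mc P$ has finite depth.

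Jacobians have been used before to bound free entropy, from below in \cite{shl3} and from above in \cite{jun2}, \cite{shl4}. The sharpest upper bounds there assume that a Fuglede--Kadison determinant is positive. Our difficulty is that the hypothesis $Y\in W^*(X)$ comes with no rate of approximation, so the entropy of $X$ must be known up to a bounded error at all scales. We obtain such a formula, with an error which does not depend on the coefficients of $X$, and without any hypothesis on determinants. There are two ingredients. The first is that semicircular elements and Haar unitaries maximize determinants of polynomials up to a constant. This is related to the capacity formula of Mai and Speicher \cite{ms}, and our proof uses a normalization of the Dyson equation taken from \cite{aek}. The second is an estimate for images of polynomial maps in the manner of Yomdin \cite{yom}, with constants which grow only exponentially in the dimension.

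Section \ref{sec:graph} fixes notation for graph algebras and their Jacobians. The determinant inequality is proved in Section \ref{sec:det}, and the entropy formula in Section \ref{sec:cov}. In Section \ref{sec:main} we deduce the Jacobian criterion and compute $\delta_0$. Section \ref{sec:der} classifies the closable derivations of $Gr_0(\mc P)$ and completes the proof of $(*)$.

\section{Free graph algebras}\label{sec:graph}

Let $\Gamma$ be a connected, locally finite graph with vertex set $V$ and weights $\mu:V\to(0,\infty)$. Let $E$ be its set of oriented edges. An edge $e$ has origin $o(e)$, terminus $t(e)$ and reverse $\bar e$; for a loop we allow $\bar e=e$. Let $\mc F$ be the Hilbert space with orthonormal basis the finite paths, including the vertices. Let $p_v$ be the projection onto the paths starting at $v$. Let $\ell(e)$ send $\gamma$ to $e\gamma$ when this is a path, and to zero otherwise. Put
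\begin{equation*}
s_e=\mu(o(e))^{1/2}\ell(e)+\mu(t(e))^{1/2}\ell(\bar e)^*,
\end{equation*}
so that $s_e=p_{o(e)}s_ep_{t(e)}$ and $s_e^*=s_{\bar e}$. For a path $\gamma$ we write $\ell(\gamma)$ and $s_\gamma$ for the corresponding products.

The $p_v$ and $s_e$ generate a $*$-algebra $\mc A$ with basis $(s_\gamma)$, graded by path length. Its weak closure $\mc M$ has a faithful normal trace $\Tr(a)=\sum_v\mu(v)\langle av,v\rangle$, and $(s_e)$ is a semicircular family over the algebra of the $p_v$ \cite{shl2}. The map $a\mapsto\sum_v\mu(v)^{1/2}av$ identifies $L^2(\mc M)$ with $\mc F$, and $\mc A$ with the space $\mc F_0$ of finitely supported vectors. One vertex of weight $1$ with $n$ loops $e=\bar e$ gives $n$ free semicircular elements.

\subsection{Planar algebras}\label{sec:pa}
Let $\Gamma$ be the principal graph of $\mc P$, with root $*$, and let $\mu$ be the dimension function. Thus $\mu(*)=1$ and $\sum_{t(e)=w}\mu(o(e))=\delta\mu(w)$. Write $p=p_*$. We use two known facts.
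\begin{enumerate}
\item The expansion of $P_n$ in loops of length $2n$ at $*$ identifies $Gr_0(\mc P)$ and its trace with $A=p\mc Ap$, after each edge is rescaled by a positive constant. Also $\mc M$ is a factor, and $M_0=p\mc Mp$ \cite{gjs1}, \cite{gjs2}, \cite{ks}.
\item The norm closure of $\mc A$ is simple \cite{hp}.
\end{enumerate}
By (2), $p_v$ is at distance less than $1$ from $p_v\mc Ap\mc Ap_v$. So there is a finite column $a_v$ over $p\mc Ap_v$ such that $a_v^*a_v$ is invertible in $p_v\mc Mp_v$. We fix these, with $a_*=p$, and set
\begin{equation*}
\alpha_v=(a_v^*a_v)^{-1}a_v^*,\qquad b_v=a_v^*,\qquad \beta_v=\alpha_v^*,\qquad\text{so that }\ \alpha_va_v=b_v\beta_v=p_v.
\end{equation*}
A loop at $*$ is a product of matrices $a_{o(e)}s_e\alpha_{t(e)}$, and $\alpha_v$ is $b_v$ times a function of $a_vb_v$. Hence the entries of the $a_vb_v$ and $a_{o(e)}s_eb_{t(e)}$ generate $M_0$. In particular $A$ contains a finite generating tuple when $\mc P$ has finite depth.

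\subsection{Jacobians}
From here to the end of Section \ref{sec:main} we treat two cases together. In the \textit{semicircular case}, $\mc A$ is as above with $\Gamma$ finite. In the \textit{group case}, $\mc A=\C\F_n$ and $\mc M=L(\F_n)$. Here there is one vertex, of weight $1$, the $s_e$ for $e\in E=\{1,\dotsc,n\}$ are the group generators, and degree means word length.

Give $L^2(\mc M)\otimes L^2(\mc M)$ the bimodule structure $a(\xi\otimes\eta)b=a\xi\otimes\eta b$. Derivations of $\mc A$ are always assumed to vanish on the $p_v$. By $D\mapsto(D(s_e))_e$, those with values in this bimodule are identified with
\begin{equation*}
\mc D=\bigoplus_{e\in E}p_{o(e)}L^2(\mc M)\otimes L^2(\mc M)p_{t(e)}.
\end{equation*}
A \textit{tuple} will mean a finite tuple of self-adjoint elements. The \textit{Jacobian} of a tuple $X$ in $\mc A$ is the map $J_X:D\mapsto(D(X_i))_i$. It is given by a matrix over $\mc A\odot\mc A^{op}$, where $\odot$ is the algebraic tensor product. We also write $\Tr$ for the unnormalized trace which $\Tr\otimes\Tr$ induces on matrices. Let $\Pi_X$ be the projection onto $\ker J_X\subset\mc D$, let $\rk(X)$ be the trace of the support of $J_X^*J_X$, and put
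\begin{equation*}
\mc L(X)=\tfrac12\Tr\log(1+J_X^*J_X).
\end{equation*}
By dominated convergence,
\begin{equation}\label{eq:rank}
\lim_{\kappa\to0}\frac{\mc L(X/\kappa)}{|\log\kappa|}=\rk(X).
\end{equation}

A \textit{system} $x$ is a unital $*$-homomorphism $a\mapsto a(x)$ from $\mc A$ into a von Neumann algebra with a faithful normal finite trace, such that $p_v(x)$ has trace $\mu(v)$. We write $x_e=s_e(x)$ and $|x|^2=\sum_e\Tr(x_e^*x_e)$. The inclusion $\mc A\subset\mc M$ is the system $s$. Evaluating both tensor factors at $x$ defines $J_X(x)$ and $\mc L(X;x)$.

\section{A maximal property of determinants}\label{sec:det}

In this section traces are normalized, and $\Delta(a)=\exp\tau(\log|a|)$ is the Fuglede--Kadison determinant. It is multiplicative, it equals $1$ on unipotent triangular matrices, and $\Delta(a)\leq\|a\|_2$.

\begin{theorem}\label{detmax}
Given $\mc A$, $d$ and $R$, there is a constant $C$ with the following property. If $\mc N$ is a tracial von Neumann algebra, $T\in\mc N\odot\mc A$ has degree at most $d$, and $x$ is a system with $|x|\leq R$, then
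\begin{equation*}
\Delta(T(x))\leq C\,\Delta(T(s)).
\end{equation*}
\end{theorem}

We first treat self-adjoint elements of degree one.

\begin{lemma}\label{pencil}
In the semicircular case, let $\mc B=\mc N\otimes\C^V$ and $H=h_0+Y$, where $h_0=h_0^*\in\mc B$ and $Y=\sum_eh_e\otimes s_e$ with $h_{\bar e}=h_e^*\in\mc N$. Then for every system $x$,
\begin{equation*}
\Delta(H(x))\leq \exp(1/2)\Bigl(2+\Bigl(\sum_e\frac{\|x_e\|_2^2}{\|s_e\|_2^2}\Bigr)^{1/2}\Bigr)\Delta(H(s)).
\end{equation*}
\end{lemma}

\begin{proof}
For $\eta>0$ let $G=E_{\mc B}((i\eta-H(s))^{-1})$. Then $-\im G$ is positive and invertible. The element $Y(s)$ is semicircular over $\mc B$ with covariance $S(b)=E_{\mc B}(Y(s)bY(s))$, so $G$ satisfies the Dyson equation \cite{spe}
\begin{equation}\label{eq:dyson}
i\eta-h_0=G^{-1}+S(G).
\end{equation}
We claim that
\begin{equation}\label{eq:bethe}
\log\Delta(i\eta-H(s))=-\log\Delta(G)+\tfrac12\re\tau(GS(G)).
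\end{equation}
The derivative in $\eta$ of the left side is $\re\tau(iG)$. By \eqref{eq:dyson}, that of $\log\Delta(G^{-1})$ is $\re\tau(G(i-S(G')))$. Since $\tau(aS(b))=\tau(S(a)b)$, that of the last term is $\re\tau(GS(G'))$. So the two sides differ by a constant, which is seen to be zero as $\eta\to\infty$.

Following \cite{aek}, put $B=-\im G$ and write $G=B^{1/2}(Z-i)B^{1/2}$ with $Z$ self-adjoint. Then $G=QUQ^*$, where
\begin{equation*}
Q=B^{1/2}|Z-i|^{1/2},\qquad U=(Z-i)|Z-i|^{-1}.
\end{equation*}
Here $U$ is unitary, and $W=-\im U$ is positive and invertible. Let $\widetilde S(b)=Q^*S(QbQ^*)Q$. Equation \eqref{eq:dyson} becomes
\begin{equation}\label{eq:dyson2}
Q^*(i\eta-h_0)Q=U^*+\widetilde S(U).
\end{equation}
Its imaginary part gives $\widetilde S(W)\leq W$. As $\widetilde S$ is completely positive, its powers are uniformly bounded on $\mc B$. By symmetry they are uniformly bounded on $L^1(\mc B)$, and by interpolation on $L^2(\mc B)$. Since $\widetilde S$ is self-adjoint on $L^2(\mc B)$, it is a contraction there.

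This has two consequences. First, $|\tau(GS(G))|=|\tau(U\widetilde S(U))|\leq1$, so \eqref{eq:bethe} gives
\begin{equation*}
\Delta(G)^{-1}\leq\exp(1/2)\,\Delta(i\eta-H(s)).
\end{equation*}
Second, since the $s_e$ are orthogonal, writing $Q=\sum_vQ_v\otimes p_v$ we have
\begin{equation*}
\sum_e\|Q_{o(e)}^*h_eQ_{t(e)}\|_2^2\,\|s_e\|_2^2=\|Q^*Y(s)Q\|_2^2=\tau(\widetilde S(1))\leq1.
\end{equation*}
By Cauchy--Schwarz, $\|Q^*Y(x)Q\|_2^2\leq\sum_e\|x_e\|_2^2/\|s_e\|_2^2$. Finally, \eqref{eq:dyson2} and $\Delta(Q)^2=\Delta(G)$ give
\begin{equation*}
\Delta(G)\Delta(i\eta-H(x))=\Delta\bigl(U^*+\widetilde S(U)-Q^*Y(x)Q\bigr)\leq2+\|Q^*Y(x)Q\|_2.
\end{equation*}
Combine these estimates and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{detmax}]
In the semicircular case write $T=\sum_wt_ws_w$, where $t_w\in\mc N\otimes\C^V$ and $w$ runs over the $K$ words of length at most $d$ in $E$. Define a $K\times K$ matrix $L$ as follows. The row of the empty word is $(t_w)_w$. The row of $ew$ has $1$ in column $ew$, has $-s_e$ in column $w$, and is zero elsewhere. Replacing the first row by $(1,0,\dotsc,0)$ gives a unipotent triangular matrix $L_0$, and $LL_0^{-1}$ is upper triangular with diagonal $(T,1,\dotsc,1)$. So $\Delta(T(x))=\Delta(L(x))^K$ for every system $x$. Now apply Lemma \ref{pencil} to $\left(\begin{smallmatrix}0&L\\L^*&0\end{smallmatrix}\right)$, which has the same determinant as $L$.

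In the group case make the same construction with words in the generators and their inverses. Multiply each row of the form $(1,-s_e^{-1})$ on the left by $s_e$. We get $L=l_0+\sum_el_e\otimes s_e$, containing no inverses, with $\Delta(T(x))=\Delta(L(x))^K$ for unitary $x$. This $L$ can be evaluated at arbitrary operators. Let $(c_e)$ be free circular elements of variance $1$. The semicircular case, applied to $y\mapsto L(y/2)$, gives $\Delta(L(x))\leq C'\Delta(L(c/2))$. By polar decomposition we may take $c_e/2=s_eh_e$, where $0\leq h_e\leq1$ and $(h_e)$ is free from $(s_e)$. It remains to show that $\Delta(L(sh))\leq\Delta(L(s))$.

For $\eta>0$ put $\varphi(a)=\tau\log(\eta+a^*a)$. It suffices to show that $\varphi(L(sh))\leq\varphi(L(s))$. By norm continuity we may assume that $h_e=\sum_jz_{ej}q_{ej}$, for finite partitions of unity $(q_{ej})_j$ and scalars $|z_{ej}|\leq1$. Then $\varphi(L(sh))$ is subharmonic in each $z_{ej}$, because for $a=a_0+za_1$ we have
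\begin{equation*}
\frac{\partial^2\varphi(a)}{\partial z\,\partial\bar z}=\eta\,\tau\bigl((\eta+a^*a)^{-1}a_1^*(\eta+aa^*)^{-1}a_1\bigr)\geq0.
\end{equation*}
When all $|z_{ej}|=1$, the $s_eh_e$ are free Haar unitaries and the value is $\varphi(L(s))$. The maximum principle finishes the proof.
\end{proof}

\begin{corollary}\label{Lmax}
If $X$ is a tuple of degree at most $d$ and $|x|\leq R$, then $\mc L(X;x)\leq\mc L(X)+C$, where $C$ depends only on $\mc A$, $d$ and $R$.
\end{corollary}

\begin{proof}
The $E\times E$ matrix $T=1+J_X^*J_X$ has degree at most $2d$ in each tensor factor. Apply Theorem \ref{detmax} to the first factor, with the second absorbed in $\mc N$. Then pass to opposite algebras and apply it to the second. This gives $\Delta(T(x,x))\leq C\Delta(T(s,x))\leq C^2\Delta(T(s,s))$.
\end{proof}

\section{Covering numbers of polynomial images}\label{sec:cov}

For a subset $S$ of a Euclidean space, let $\cov(S)$ be the least number of unit balls which cover it. Let $B_R$ be the ball of radius $R$ about the origin, $\omega_m$ the volume of the unit ball in $\R^m$, and $\mc H^a$ Hausdorff measure. By the usual packing argument, for $S\subset\R^m$,
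\begin{equation}\label{eq:pack}
2^{-m}\cov(S)\leq\vol(S+B_1)/\omega_m\leq2^m\cov(S).
\end{equation}
We say that polynomials \textit{cut out} a manifold if it is their common zero set and their gradients are independent along it.

\begin{proposition}\label{geom}
Let $\mc X\subset\R^N$ be a manifold of dimension $a$, cut out by quadratic polynomials $g=(g_1,\dotsc,g_{N-a})$; we allow $\mc X=\R^N$. Let $F:\R^N\to\R^m$ be a polynomial map of degree at most $d$. Let $T_x$ be the differential of $F|_{\mc X}$ at $x$, and put $j(x)=\det(1+T_x^*T_x)^{1/2}$. Then for Borel $\Omega\subset\mc X\cap B_R$,
\begin{equation*}
C^{-(N+m)}\,\omega_a^{-1}\int_\Omega j\,d\mc H^a\ \leq\ \cov(F(\Omega))\ \leq\ C^{N+m}\sup_{\mc X\cap B_{R+3}}j,
\end{equation*}
where $C$ depends only on $d$ and $R$.
\end{proposition}

\begin{proof}
We may assume $d\geq2$. Let $Z\subset\R^L$ be a manifold of dimension $b$ cut out by polynomials of degree at most $d$, and let $\pi$ be a coordinate projection. Then
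\begin{equation}\label{eq:bezout}
\int_{Z\cap\pi^{-1}(B_\rho)}\Jac(\pi|_Z)\,d\mc H^b\leq(2d)^L\omega_b\rho^b.
\end{equation}
Indeed, by Cauchy--Binet the integrand is at most the sum of the Jacobians of the further projections onto $b$ coordinates. There are at most $2^L$ of these. Each maps the domain of integration into a $b$-dimensional ball of radius $\rho$, and by B\'ezout's theorem each value has at most $d^L$ regular preimages. So \eqref{eq:bezout} follows from the area formula.

Define $G:\mc X\times\R^m\to\R^m$ by $G(x,z)=F(x)+z$. This is a submersion with normal Jacobian $\det(1+T_xT_x^*)^{1/2}=j(x)$. Put $U=G(\Omega\times B_1)=F(\Omega)+B_1$. By \eqref{eq:pack} it suffices to estimate $\vol(U)/\omega_m$. The coarea formula and \eqref{eq:bezout} give
\begin{equation*}
\omega_m\int_\Omega j\,d\mc H^a=\int_U\mc H^a\bigl(G^{-1}(y)\cap(\Omega\times B_1)\bigr)\,dy\leq(2d)^{N+m}\omega_a(R+1)^a\vol(U),
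\end{equation*}
which is the lower bound.

For the upper bound, consider the map
\begin{equation*}
\Psi:(\mc X\times\R^m)\times\R^m\times\R^{N-a}\to\R^{N+m},\qquad\Psi(w,\lambda,\nu)=w-\nabla(\lambda\cdot G+\nu\cdot g)(w).
\end{equation*}
By Sard's theorem it has a regular value $w_0$ with $|w_0|<1$. Then $Z=\Psi^{-1}(w_0)$ is an $m$-dimensional manifold, cut out by polynomials of degree at most $d$ in at most $2(N+m)$ variables. Let $\pi(w,\lambda,\nu)=w$. For $y\in U$, a point $w$ of $G^{-1}(y)$ nearest to $w_0$ lies in $B_{R+3}$, and lies in $\pi(Z)$ by the Lagrange multiplier rule. So $G\circ\pi$ maps $Z\cap\pi^{-1}(B_{R+3})$ onto a set containing $U$. The Jacobian of $G$ on any $m$-dimensional tangent subspace is at most $j$. By the area formula and \eqref{eq:bezout},
\begin{equation*}
\vol(U)\leq(2d)^{2(N+m)}\omega_m(R+3)^m\sup_{\mc X\cap B_{R+3}}j.\qedhere
\end{equation*}
\end{proof}

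We now apply this to matrices. Put $k_v=\lfloor k\mu(v)\rfloor$, let $\mc M_k$ be the algebra of operators on $\bigoplus_v\C^{k_v}$, and let $p_v\in\mc M_k$ be the coordinate projections. Give $\mc M_k$ the usual trace divided by $k$, and the resulting norm $\|\cdot\|_2$. Tuples carry the $\ell^2$ sum of these norms.

In the semicircular case let $\mc X_k$ be the Euclidean space of families $x_e=x_{\bar e}^*\in p_{o(e)}\mc M_kp_{t(e)}$. Let $\gamma_k$ be the probability measure on it with density proportional to $\exp(-k^2|x|^2/2)$. In the group case let $\mc X_k=U(k)^n$, which is cut out by the equations $x_e^*x_e=1$, and let $\gamma_k$ be Haar measure. In both cases the moments of $x$ converge in probability to those of $s$ \cite{voi1}, \cite{shl1}. Also there is $R_0>\max_e\|s_e\|$ such that the sets
\begin{equation*}
\mc X_k^0=\{x\in\mc X_k:\|x_e\|\leq R_0\text{ for all }e\}
\end{equation*}
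have measure tending to $1$. With $a=\dim\mc X_k$, there is a constant $C$ such that
\begin{equation}\label{eq:density}
\gamma_k\leq C^{k^2}\omega_a^{-1}\mc H^a.
\end{equation}
For the Gaussian this follows from $\omega_a(k^2/2\pi)^{a/2}\leq\exp(k^2/2)$. The Gaussian case shows that the self-adjoint $k\times k$ contractions have volume at least $c^{k^2}\omega_{k^2}$ for some $c>0$. On this set $h\mapsto\exp(ih)$ is injective with Jacobian at least $(\sin1)^{k^2}$, which gives the group case.

\begin{theorem}\label{entropy}
Let $X$ be a tuple in $\mc A$, and let $\Omega_k\subset\mc X_k^0$ be Borel sets with $\gamma_k(\Omega_k)\to1$. Then
\begin{equation*}
\limsup_{k\to\infty}\bigl|k^{-2}\log\cov(X(\Omega_k))-\mc L(X)\bigr|\leq C,
\end{equation*}
where $C$ depends only on $\mc A$ and on the length and degree of $X$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{geom} to $F(x)=X(x)$. Here $N$ and $m$ are $O(k^2)$, and $\mc X_k^0\subset B_R$ for a fixed $R$. The tangent space of $\mc X_k$ is a real form of $\bigoplus_ep_{o(e)}\mc M_kp_{t(e)}$. The complexification of $T_x$ is $J_X(x)$, where $a\otimes b^{op}$ acts by $y\mapsto ayb$. Thus
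\begin{equation*}
k^{-2}\log j(x)=\tfrac12\Tr\log(1+J_X(x)^*J_X(x)).
\end{equation*}

In the semicircular case we turn $x$ into a system by adding a one-dimensional summand of trace $\mu(v)-k_v/k$ at each vertex where this is positive, with the $x_e$ zero on these summands. This adds only nonnegative terms to the right side. So Corollary \ref{Lmax} gives $k^{-2}\log j\leq\mc L(X)+C$ on $\mc X_k\cap B_{R+3}$, and the upper bound follows.

By convergence of moments, $k^{-2}\log j\geq\mc L(X)-1$ on a subset of $\Omega_k$ of measure tending to $1$. Together with \eqref{eq:density}, this gives the lower bound.
\end{proof}

\section{Free entropy dimension of polynomial generators}\label{sec:main}

The constant in Theorem \ref{entropy} is unchanged when the entries of $X$ are rescaled independently. This is what leads to the Jacobian criterion.

\begin{theorem}\label{criterion}
Let $X$ and $Y$ be tuples in $\mc A$, and let $\mc Q$ be the von Neumann algebra generated by $X$ and the $p_v$. Suppose that $Y$ is at $\|\cdot\|_2$-distance less than $\epsilon$ from a tuple in $\mc Q$. Then
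\begin{equation*}
\Tr\log\bigl(1+\epsilon^{-2}J_Y\Pi_XJ_Y^*\bigr)\leq C,
\end{equation*}
where $C$ depends only on $\mc A$ and on the lengths and degrees of $X$ and $Y$. In particular, if $Y$ lies in $\mc Q$, then every $D\in\mc D$ which vanishes on $X$ vanishes on $Y$.
\end{theorem}

\begin{proof}
Choose a tuple $f$ of polynomials in $X$ and the $p_v$ with $\|Y-f(X)\|_2<\epsilon$. The sets
\begin{equation*}
\Omega_k=\{x\in\mc X_k^0:\|Y(x)-f(X(x))\|_2<\epsilon\}
\end{equation*}
have measure tending to $1$. On $X(\mc X_k^0)$ the map $f$ has a Lipschitz constant $\Lambda\geq1$ for $\|\cdot\|_2$ which is independent of $k$. Put $\kappa=\epsilon/\Lambda$.

If $x,x'\in\Omega_k$ and $\|X(x)-X(x')\|_2\leq2\kappa$, then $\|Y(x)-Y(x')\|_2\leq4\epsilon$. So a cover of $(X/\kappa)(\Omega_k)$ by unit balls gives a cover of $(X/\kappa,Y/\epsilon)(\Omega_k)$ by equally many sets of diameter at most $5$. A set of diameter $5$ in $\R^m$ is covered by $11^m$ unit balls. Applying Theorem \ref{entropy} to both tuples, we get
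\begin{equation*}
\mc L(X/\kappa,Y/\epsilon)-\mc L(X/\kappa)\leq C/2,
\end{equation*}
with $C$ independent of $\epsilon$, $f$ and $\kappa$.

Put $S=1+\kappa^{-2}J_X^*J_X$. By multiplicativity of the determinant, twice the left side is
\begin{equation*}
\Tr\log(S+\epsilon^{-2}J_Y^*J_Y)-\Tr\log S=\Tr\log(1+\epsilon^{-2}J_YS^{-1}J_Y^*).
\end{equation*}
Since $S^{-1}\geq\Pi_X$, the inequality follows. If $Y$ lies in $\mc Q$ it holds for all $\epsilon>0$, which forces $J_Y\Pi_X=0$.
\end{proof}

We use Jung's description of free entropy dimension \cite{jun1}. Let $\Gamma_R(X;l,k,\eta)$ be the set of tuples of self-adjoint $k\times k$ matrices of norm at most $R$ whose moments of order at most $l$ are within $\eta$ of those of $X$. Then
\begin{equation}\label{eq:jung}
\delta_0(X)=\limsup_{\kappa\to0}\frac{1}{|\log\kappa|}\sup_R\,\inf_{l,\eta}\,\limsup_{k\to\infty}k^{-2}\log\cov\bigl(\kappa^{-1}\Gamma_R(X;l,k,\eta)\bigr).
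\end{equation}

\begin{lemma}\label{dimrank}
Suppose that $\mc M$ is a factor, and that $p=p_*$ for a vertex $*$ of weight $1$. If a tuple $X$ in $p\mc Ap$ generates $p\mc Mp$, then $\delta_0(X)=\rk(X)$.
\end{lemma}

\begin{proof}
For large $R$, the set of $x\in\mc X_k^0$ with $X(x)\in\Gamma_R(X;l,k,\eta)$ has measure tending to $1$. So $\delta_0(X)\geq\rk(X)$ by Theorem \ref{entropy} and \eqref{eq:rank}.

For the converse it suffices, by the same two results, to prove the following. Given $\kappa$ and $R$, there are $l,\eta$ such that $\Gamma_R(X;l,k,\eta)$ lies within $\kappa$ of $X(\mc X_k^0)$ for all large $k$. Suppose not. Then there are $k_i\to\infty$ and bounded tuples $y_i$, converging in moments to $X$, at distance more than $\kappa$ from $X(\mc X_{k_i}^0)$. Let $\mc U$ be a tracial ultraproduct of the $\mc M_{k_i}$. The $y_i$ define a trace-preserving embedding $\pi:p\mc Mp\to p\mc Up$.

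Choose finitely many partial isometries $w_j\in\mc M$, with $w_0=p$ and $w_j^*w_j\leq p$, whose ranges partition the $p_v$. As $\mc U$ is a factor, there are $w_j'\in\mc U$, with $w_0'=p$ and $w_j'^*w_j'=\pi(w_j^*w_j)$, whose ranges partition the $p_v$ in the same way. Then $a\mapsto\sum_{j,j'}w_j'\pi(w_j^*aw_{j'})w_{j'}'^*$ extends $\pi$ to $\mc M$ and fixes each $p_v$. Lift the image of $s$ to a sequence $x_i\in\mc X_{k_i}^0$. Then $\|X(x_i)-y_i\|_2\to0$ along the ultrafilter, a contradiction.
\end{proof}

\begin{theorem}\label{main}\hfill
\begin{enumerate}
\item Let $n\geq2$, and let $\mc A$ be $\C\F_n$ or the algebra generated by $n$ free semicircular elements. Every tuple $X$ in $\mc A$ which generates $\mc M\simeq L(\F_n)$ satisfies $\delta_0(X)=\rk(X)=n$.
\item Let $\mc P$ have finite depth. Every tuple $X$ in $Gr_0(\mc P)$ which generates $M_0$ satisfies $\delta_0(X)=\rk(X)=r_0$.
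\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{dimrank} we only need to find $\rk(X)$. In (1), Theorem \ref{criterion} shows that an element of $\ker J_X$ vanishes on $\mc A$. So $\ker J_X=0$ and $\rk(X)=n$.

In (2) it shows that $\ker J_X=\{D\in\mc D:D|_A=0\}$. Let
\begin{equation*}
\mc Z=\bigoplus_{v\neq*}p_vL^2(\mc M)\otimes L^2(\mc M)p_v.
\end{equation*}
For $\zeta\in\mc Z$, the derivation $D_\zeta(a)=a\zeta-\zeta a$ vanishes on $A$. The map $\zeta\mapsto D_\zeta$ is bounded below, since $\zeta_v=\alpha_vD_\zeta(a_v)$. Conversely suppose $D|_A=0$, and set $\zeta_v=\alpha_vD(a_v)$, so that $\zeta_*=0$. For $y\in p_v\mc Ap$, the equation $D(a_vy)=0$ gives $D(y)=-\zeta_vy$. For an edge $e$ from $v$ to $w$ we then have
\begin{equation*}
D(s_e)b_w=D(s_eb_w)-s_eD(b_w)=(s_e\zeta_w-\zeta_vs_e)b_w.
\end{equation*}
Multiplying by $\beta_w$ gives $D=D_\zeta$. So $\ker J_X\simeq\mc Z$. The even and the odd vertices each contribute $I$ to $\sum_v\mu(v)^2$, and therefore
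\begin{equation*}
\rk(X)=\sum_e\mu(o(e))\mu(t(e))-\sum_{v\neq*}\mu(v)^2=2I\delta-(2I-1)=r_0.\qedhere
\end{equation*}
\end{proof}

\begin{corollary}
The factor $L(\F_n)$ is not generated by fewer than $n$ self-adjoint elements of $\C\F_n$. If an isomorphism $L(\F_m)\to L(\F_n)$ takes $\C\F_m$ into $\C\F_n$, then $m=n$. The same statements hold for polynomials in semicircular elements. If $\mc P,\mc P'$ have finite depth and an isomorphism $M_0(\mc P)\to M_0(\mc P')$ takes $Gr_0(\mc P)$ into $Gr_0(\mc P')$, then $r_0(\mc P)=r_0(\mc P')$.
\end{corollary}

\begin{proof}
The rank of a tuple is at most its length. For the statements on isomorphisms, apply Theorem \ref{main} to a polynomial generating tuple and to its image, which have the same $\delta_0$.
\end{proof}

\begin{remark}
These results concern polynomials only. By \cite{shl5}, two self-adjoint elements of the norm closure of the semicircular polynomials already generate $L(\F_n)$. Theorem \ref{criterion} shows how such generators escape. If $X$ has $n-1$ entries of degree at most $d$, then $\Tr(\Pi_X)\geq1$. Taking $Y=(s_1,\dotsc,s_n)$, we see that the distance from $Y$ to $W^*(X)$ is bounded below in terms of $n$ and $d$ alone.
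\end{remark}

\section{Closable derivations on planar algebra factors}\label{sec:der}

In this section $\mc P$ has arbitrary depth, $\Gamma$ is its principal graph, and $M=M_0$. We keep the notation of Section \ref{sec:pa}. We write $A\odot A$, with the bimodule structure used above, for the bimodule $A\otimes A^{op}$ of \cite{cjs}. Closability refers to $\partial$ as an operator $L^2(M)\to L^2(M)\otimes L^2(M)$.

A \textit{polynomial derivation} is a derivation $D:\mc A\to\mc Ap\odot p\mc A$. It is specified by arbitrary values $D(s_e)\in p_{o(e)}\mc Ap\odot p\mc Ap_{t(e)}$, and it restricts to a derivation $A\to A\odot A$. We call it \textit{finitely supported} if $D(s_e)=0$ for all but finitely many $e$.

Recall from \cite[Section 4]{cjs} how $\delta_Q$ is defined. The box $Q$ has one string on the left, $i$ strings on top and $j$ on the bottom. Given $x\in P_n$, one attaches $Q$ to each suitably shaded string of $x$ in turn, bends the later strings of $x$ down, and sums. One then applies the conditional expectation from $M\boxtimes M$ onto $M\otimes M^{op}$. The space $\Phi$ consists of the finite sums of such boxes, with $i+j$ odd.

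\begin{lemma}\label{diagram}
The derivations $\delta_Q$, $Q\in\Phi$, are exactly the restrictions to $A$ of the finitely supported polynomial derivations.
\end{lemma}

\begin{proof}
Work in the $2$-category of $\mc P$. Write $\sigma$ for a single string of either shading, and $\sigma^i$ for $i$ parallel strings. The vertices of $\Gamma$ are simple objects, and the paths of length $i$ from $v$ to $w$ form an orthonormal basis of $\Hom(w,v\sigma^i)$. Read $Q$ as a morphism $\sigma\to\sigma^i\sigma^j$. Attaching it to a string of a loop replaces the corresponding edge $e\in\Hom(w,v\sigma)$ by $(1_v\otimes Q)e$, a combination of paths from $v$ to $w$. By \cite[Lemma 4.2]{cjs}, the conditional expectation keeps those paths which are at $*$ after $i$ steps. So $\delta_Q$ is the restriction of a polynomial derivation $D_Q$. It is finitely supported, since $v$ must be within distance $i$ of $*$.

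Conversely, fix an edge $f$ from $v$ to $w$, and let $\widehat f:\sigma\to\bar vw$ be a rotation of $f^*$. For $g:\bar v\to\sigma^i$ and $h:w\to\sigma^j$, take $Q=(g\otimes h)\widehat f$. For a simple object $v'$, the unit occurs in $v'\bar v$ only if $v'=v$. In that case the projection onto it is a nonzero multiple of $cc^*$, where $c:1\to v\bar v$ is the coevaluation. So $D_Q(s_e)=0$ unless $o(e)=v$, and then $D_Q(s_e)$ is a nonzero multiple of $(1_v\otimes g)c\otimes h(f^*e)$. This vanishes for $e\neq f$. For $e=f$ it is an arbitrary homogeneous elementary tensor in $p_v\mc Ap\odot p\mc Ap_w$, by Frobenius reciprocity.
\end{proof}

The next lemma is the only place where closability is used.

\begin{lemma}\label{tangent}
Let $\partial\in\Der_c(A)$, let $m$ be a matrix over $A$, and let $u,w$ be matrices over $M$ with $um=0$ and $mw=0$. Then $u\,\partial(m)\,w=0$.
\end{lemma}

\begin{proof}
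We may assume $\|m\|<1$. Let $h=\left(\begin{smallmatrix}0&m\\m^*&0\end{smallmatrix}\right)$, with kernel projection $q$. The polynomials $f_n(\lambda)=\lambda(1-\lambda^2)^n$ tend to zero uniformly on $[-1,1]$. Their difference quotients are uniformly bounded there, and converge pointwise to the indicator function of $(0,0)$. Hence $f_n(h)\to0$ and $\partial(f_n(h))\to q\partial(h)q$ in $L^2$. So $q\partial(h)q=0$, and the upper right corner of this equation gives the result.
\end{proof}

We also need to know that division by paths cannot create nonpolynomial elements. The first step of the proof uses finite rank commutators, as in \cite{msy}.

\begin{lemma}\label{division}
Let $\xi\in p_v\mc Mp$. If $x\xi\in A$ for every $x\in p\mc Ap_v$, then $\xi\in p_v\mc Ap$.
\end{lemma}

\begin{proof}
Regard $\xi$ as a vector of $\mc F$, and suppose that $\xi\notin\mc F_0$.

Let $R_f$ delete the last edge of a path ending with $f$, and annihilate the other paths. The range of $[R_f,s_e]$ lies in the span of the vertices. Choose $n$ at least the degrees of the entries of $a_v$ and $a_v\xi$. Consider the vectors $\eta\in p_v\mc F$ for which the entries of $a_v\eta$ are supported on paths of length at most $n$. They form a space which contains $\xi$ and is invariant under the $R_f$. It is finite-dimensional, because $a_v$ is left invertible. So the matrix $(\langle\xi,\gamma\gamma'\rangle)_{\gamma,\gamma'}$ has finite column rank. Its row rank is then finite too, which says that the vectors $\ell(\gamma)^*\xi$ span a finite-dimensional space $F$.

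The operators $\ell(e)$ and $\ell(e)^*$ act on $\mc F/\mc F_0$, where they satisfy $\sum_{o(e)=w}\ell(e)\ell(e)^*=p_w$. Let $W_n$ be the image there of $\sum_{|\gamma|=n}\ell(\gamma)F$. Then $W_n\subset W_{n+1}$ and $\ell(e)^*W_{n+1}\subset W_n$. The image $N$ of $\mc A\xi$ lies in $W=\bigcup_nW_n$, and $pN=0$ by hypothesis. We claim that $N\subset W_0$. Let $\eta\in p_wN\cap W_n$ with $n\geq1$, and choose a path $\gamma$ from $*$ to $w$. Then $s_\gamma\eta=0$. But $s_\gamma\eta$ is a nonzero multiple of $\ell(\gamma)\eta$ modulo $W_{n+|\gamma|-1}$. Applying $\ell(\gamma)^*$ gives $\eta\in W_{n-1}$, which proves the claim. So $N$ is a finite-dimensional space invariant under all the $s_e$.

Let $\xi_n$ be the component of $\xi$ on paths of length $n$, and put $g(\lambda)=\sum_n\lambda^n\|\xi_n\|^2$. The number $\|\xi_n\|^2$ is a fixed matrix coefficient of the $n$-th power of $\sum_e\ell(e)^*\otimes\overline{\ell(e)^*}$ on $F\otimes\overline F$. So $g$ is rational. It is not a polynomial, and its series has nonnegative coefficients and converges at $1$. Its radius of convergence is therefore a pole $r^2$, with $1<r<\infty$. Taking a limit along an ultrafilter, define
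\begin{equation*}
(\eta,\eta')=\lim_{\lambda\uparrow r^2}g(\lambda)^{-1}\sum_n\lambda^n\langle\eta_n,\eta_n'\rangle.
\end{equation*}
This vanishes on $\mc F_0$, and it is finite on $W$ because the $\ell(e)$ and $\ell(e)^*$ are uniformly bounded for these weighted norms. Also $(\xi,\xi)=1$. Pass to the associated Hilbert space, and write $\dagger$ for its adjoint. The operator $L_e=r^{-1}\ell(e)$ has $L_e^\dagger=r\ell(e)^*$. So $L_e^\dagger L_e=p_{t(e)}$, $\sum_{o(e)=w}L_eL_e^\dagger=p_w$, and
\begin{equation*}
s_e=r\mu(o(e))^{1/2}L_e+r^{-1}\mu(t(e))^{1/2}L_{\bar e}^\dagger.
\end{equation*}
In $s_e^\dagger s_e-s_{\bar e}s_{\bar e}^\dagger$ the cross terms cancel, and we find
\begin{equation}\label{eq:hypo}
\sum_{t(e)=w}(s_e^\dagger s_e-s_{\bar e}s_{\bar e}^\dagger)=(r^2-r^{-2})(\delta-1)\mu(w)p_w.
\end{equation}
Let $P$ be the projection onto the image of $N$. It is nonzero, has finite rank, and lies under finitely many $p_w$. By invariance, $\|s_eP\|_{HS}=\|Ps_eP\|_{HS}\leq\|Ps_e\|_{HS}$. So the trace of $P\sum_e(s_e^\dagger s_e-s_es_e^\dagger)$ is at most zero. This contradicts \eqref{eq:hypo}, since $r>1$ and $\delta>1$.
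\end{proof}

\begin{theorem}\label{closable}
Every $\partial\in\Der_c(A)$ is the restriction of a polynomial derivation. Moreover, $\Der_c(A)=\{\delta_Q:Q\in\Phi\}$ if and only if $\mc P$ has finite depth.
\end{theorem}

\begin{proof}
Fix a vertex $v$, and drop it from the notation $a_v,b_v,\alpha_v,\beta_v$. Put $H=p_v\mc Mp$, $K=p\mc Mp_v$, $H^0=p_v\mc Ap$ and $K^0=p\mc Ap_v$. For $x\in K^0$ and $y\in H^0$, apply Lemma \ref{tangent} with
\begin{equation*}
m=\begin{pmatrix}ab&ay\\xb&xy\end{pmatrix},\qquad u=\begin{pmatrix}-x\alpha&1\end{pmatrix},\qquad w=\begin{pmatrix}-\beta y\\1\end{pmatrix}.
\end{equation*}
The result is
\begin{equation}\label{eq:leibniz}
\partial(xy)=D_1(x)y+xD_2(y),
\end{equation}
where $D_1(x)=\partial(xb)\beta-x\alpha\partial(ab)\beta\in M\odot K$ and $D_2(y)=\alpha\partial(ay)\in H\odot M$. For $\zeta\in H\odot K$, equation \eqref{eq:leibniz} remains true if $D_1(x),D_2(y)$ are replaced by $D_1(x)+x\zeta$, $D_2(y)-\zeta y$. We make two such replacements.

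Let a bar denote reduction of the first tensor factor modulo $A$ or $H^0$. Then $\overline{D_1(x)}\,y+x\overline{D_2(y)}=0$. Put $\zeta=D_2(b)\beta$. Taking $y=b$ gives $\overline{D_1(x)}=-x\bar\zeta$, and hence $x(\overline{D_2(y)}-\bar\zeta y)=0$ for all $x$. By Lemma \ref{division}, the maps $H/H^0\to M/A$ given by the elements $x$ are jointly injective. So $\overline{D_2(y)}=\bar\zeta y$. After replacement by $\zeta$ we thus have $D_1(x)\in A\odot K$ and $D_2(y)\in H^0\odot M$.

Next choose a linear left inverse $\Lambda$ of the map $h\mapsto ah$ from $H^0$ to columns over $A$. Put $\zeta'=(\Lambda\otimes\mathrm{id})D_1(a)$. By \eqref{eq:leibniz},
\begin{equation*}
D_2(y)+\zeta'y=(\Lambda\otimes\mathrm{id})\partial(ay)\in H^0\odot A.
\end{equation*}
After replacement by $-\zeta'$, the map $D_2$ takes values in $H^0\odot A$. We do this for every $v\neq*$, and take $D_1=D_2=\partial$ for $v=*$.

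Now let $e$ be an edge from $v$ to $w$, and let $y\in p_w\mc Ap$. Expanding $\partial(a_vs_ey)$ by \eqref{eq:leibniz} at $v$ and at $w$ gives
\begin{equation}\label{eq:edge}
D_2(s_ey)-s_eD_2(y)=\theta_ey,\qquad\text{where }\ \theta_e=\alpha_v\bigl(D_1(a_vs_e)-D_1(a_v)s_e\bigr).
\end{equation}
So $\theta_ey\in p_v\mc Ap\odot A$ for all $y$. Since $\theta_e=(\theta_eb_w)\beta_w$, we can write $\theta_e=\sum_i\xi_i\otimes\eta_i$ with linearly independent $\xi_i\in p_v\mc Ap$. Then $\eta_iy\in A$ for all $y$, and Lemma \ref{division} applied to $\eta_i^*$ gives $\eta_i\in p\mc Ap_w$. Thus $D(s_e)=\theta_e$ defines a polynomial derivation. By \eqref{eq:edge} and induction on path length, $D=D_2$ on $\mc Ap$. In particular $D|_A=\partial$.

The $\delta_Q$ are closable by \cite[Corollary 4.6]{cjs}. If $\Gamma$ is finite, Lemma \ref{diagram} now shows that there are no other closable derivations.

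Suppose that $\Gamma$ is infinite. For each $n\geq1$ choose an edge $e_n$ from a vertex at distance $n$ from $*$ to one at distance $n+1$. Let $D_n(s_{e_n})=s_\gamma\otimes s_{\gamma'}$, where $\gamma$ is a geodesic from $o(e_n)$ to $*$ and $\gamma'$ is a geodesic from $*$ to $t(e_n)$. Let $D_n$ vanish on the other oriented edges. Then $\partial_n=D_n|_A$ raises path length by exactly $2n$, and it is nonzero on a loop which contains $e_n$ once. By Lemma \ref{diagram} and \cite[Proposition 4.5]{cjs}, the functional $(\tau\otimes\tau)\circ\partial_n$ is bounded for $\|\cdot\|_2$. Choose $c_n>0$ so small that the same is true for $\partial=\sum_nc_n\partial_n$, a sum which is finite on each element of $A$. The identity
\begin{equation*}
y\,\partial(x)\,z=\partial(yxz)-\partial(y)xz-yx\,\partial(z)
\end{equation*}
shows that $x\mapsto(\tau\otimes\tau)(y\,\partial(x)\,z)$ is bounded for $\|\cdot\|_2$ whenever $y,z\in A$. So $\partial^*$ is densely defined and $\partial$ is closable. But $\partial$ raises path length by unbounded amounts, which no $\delta_Q$ does.
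\end{proof}

\begin{corollary}
If $\mc P$ has finite depth, then $(*)$ holds for every tuple $X$ in $Gr_0(\mc P)$ which generates $M_0$.
\end{corollary}

\begin{proof}
Regard $\mc D$ as a right $\mc M\otimes\mc M^{op}$-module. The polynomial derivations are dense in $\mc D\cdot(p\otimes p^{op})$. By Theorem \ref{closable} and Lemma \ref{diagram}, the closure in $(*)$ is therefore $\overline{J_X\mc D}\cdot(p\otimes p^{op})$. Since $\mc M$ is a factor and $\Tr(p)=1$, its dimension over $M\otimes M^{op}$ is $\rk(X)$. Now apply Theorem \ref{main}.
\end{proof}

\begin{remark}
Since $\Gamma$ is bipartite, no edge has both ends at $*$, and so a polynomial derivation never lowers the grading. The coassociative derivations $\partial_Q$ in the last remark of \cite{cjs} do lower it. By Theorem \ref{closable} the nonzero ones are not closable, as was suspected there.
\end{remark}

\begin{thebibliography}{99}

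\bibitem{aek} J. Alt, L. Erd\H{o}s and T. Kr\"uger, \textit{The Dyson equation with linear self-energy: spectral bands, edges and cusps}, Doc. Math. \textbf{25} (2020).

\bibitem{cjs} S. Curran, V. F. R. Jones and D. Shlyakhtenko, \textit{On the symmetric enveloping algebra of planar algebra subfactors}, Trans. Amer. Math. Soc. \textbf{366} (2014). Numbering follows the 2011 arXiv version.

\bibitem{gjs1} A. Guionnet, V. F. R. Jones and D. Shlyakhtenko, \textit{Random matrices, free probability, planar algebras and subfactors}, Quanta of Maths, Clay Math. Proc. \textbf{11} (2010).

\bibitem{gjs2} A. Guionnet, V. F. R. Jones and D. Shlyakhtenko, \textit{A semi-finite algebra associated to a subfactor planar algebra}, J. Funct. Anal. \textbf{261} (2011).

\bibitem{hp} M. Hartglass and D. Penneys, \textit{C$^*$-algebras from planar algebras II: the Guionnet--Jones--Shlyakhtenko C$^*$-algebras}, J. Funct. Anal. \textbf{267} (2014).

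\bibitem{jun1} K. Jung, \textit{A free entropy dimension lemma}, Pacific J. Math. \textbf{211} (2003).

\bibitem{jun2} K. Jung, \textit{The rank theorem and $L^2$-invariants in free entropy: global upper bounds}, preprint (2016).

\bibitem{ks} V. Kodiyalam and V. S. Sunder, \textit{On the Guionnet--Jones--Shlyakhtenko construction for graphs}, J. Funct. Anal. \textbf{260} (2011).

\bibitem{ms} T. Mai and R. Speicher, \textit{Fuglede--Kadison determinants of matrix-valued semicircular elements}, preprint (2024).

\bibitem{msy} T. Mai, R. Speicher and S. Yin, \textit{The free field: realization via unbounded operators and Atiyah property}, J. Funct. Anal. \textbf{285} (2023).

\bibitem{oai} OpenAI, \textit{An isomorphism of the free group factors}, preprint (September 2026), \texttt{github.com/openai/math}.

\bibitem{shl1} D. Shlyakhtenko, \textit{Random Gaussian band matrices and freeness with amalgamation}, Internat. Math. Res. Notices (1996).

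\bibitem{shl2} D. Shlyakhtenko, \textit{$A$-valued semicircular systems}, J. Funct. Anal. \textbf{166} (1999).

\bibitem{shl3} D. Shlyakhtenko, \textit{Lower estimates on microstates free entropy dimension}, Anal. PDE \textbf{2} (2009).

\bibitem{shl4} D. Shlyakhtenko, \textit{Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly $1$-bounded}, J. Operator Theory \textbf{85} (2021).

\bibitem{shl5} D. Shlyakhtenko, \textit{On the isomorphism of semicircular algebras: free complementation in free group factors}, arXiv:2610.19590.

\bibitem{spe} R. Speicher, \textit{Combinatorial theory of the free product with amalgamation and operator-valued free probability theory}, Mem. Amer. Math. Soc. \textbf{132} (1998).

\bibitem{voi1} D. Voiculescu, \textit{Limit laws for random matrices and free products}, Invent. Math. \textbf{104} (1991).

\bibitem{voi3} D. Voiculescu, \textit{The analogues of entropy and of Fisher's information measure in free probability theory III}, Geom. Funct. Anal. \textbf{6} (1996).

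\bibitem{voi4} D. Voiculescu, \textit{A strengthened asymptotic freeness result for random matrices with applications to free entropy}, Internat. Math. Res. Notices (1998).

\bibitem{yom} Y. Yomdin, \textit{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. \textbf{264} (1983).

\end{thebibliography}

\end{document}
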